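\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\un}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[The spectrum of Kac's master operator]{The spectrum of Kac's master operator and the linearized Boltzmann operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kac's master operator generates the random binary collisions of $N$ particles in $\R^3$ with conserved momentum and energy. For hard spheres, and for all non-cutoff cross sections with $\gamma+2s>0$, we show that its low-lying spectrum on symmetric functions converges as $N\to\infty$, with multiplicities, to the finite sums of eigenvalues of the linearized Boltzmann operator. In particular, the spectral gap of the particle system tends to the spectral gap of the linearized operator. We also prove that the gap is of exact order $N^{\min(\gamma+2s,0)/2}$, so that Kac's conjecture of a uniform gap holds if and only if $\gamma+2s\ge0$.
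\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Boltzmann equation}
The velocity distribution $f(t,v)\geq 0$ of a spatially homogeneous dilute gas solves $\partial_tf=Q(f,f)$, where
$$Q(g,f)=\int_{\R^3}\int_{\mathbb S^2}B(v-v_*,\sigma)\,(g'_*f'-g_*f)\,d\sigma dv_* .$$
Here $f'=f(v')$, $g'_*=g(v'_*)$, $g_*=g(v_*)$ and, with $w=v-v_*$,
$$v'=\frac{v+v_*}2+\frac{|w|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|w|}2\sigma,\qquad \cos\theta=\frac{w}{|w|}\cdot\sigma .$$
The map $(v,v_*,\sigma)\mapsto(v',v'_*,w/|w|)$ is a measure preserving involution. It leaves $|w|$ and $\theta$ unchanged, and
\begin{equation}\label{geom}
|v'-v|=|v'_*-v_*|=|w|\sin\tfrac\theta2,\qquad |v'_*-v|=|v'-v_*|=|w|\cos\tfrac\theta2 .
\end{equation}
Throughout the article the cross section is
\begin{equation}\label{kernel}
B(w,\sigma)=|w|^\gamma b(\cos\theta),\qquad -3<\gamma\le1 .
\end{equation}
After the usual symmetrization, $b$ vanishes for $\theta>\pi/2$. On $0<\theta\le\pi/2$ we assume one of the two conditions\footnote{We write $a\approx b$ when the ratio of the two quantities stays between two positive constants.}
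\begin{equation}\label{angular}
b(\cos\theta)\approx\theta^{-2-2s}\ \text{ with }0<s<1,\qquad\text{or}\qquad b(\cos\theta)\approx1 .
\end{equation}
The first is the non-cutoff case. In the second, the cutoff case, we set $s=0$. Hard spheres correspond to $\gamma=1$, $s=0$. A repulsive potential $|x|^{-r}$ with $r>1$ gives $s=1/r$ and $\gamma=1-4/r$, and Maxwellian molecules are those with $\gamma=0$. We refer to \cite{Vil} for the background.

\subsection{The linearized Boltzmann operator}
Let $\mu$ be the standard Gaussian measure on $\R^3$, which we identify with its density. Linearizing around $\mu$ with $f=\mu(1+h)$ leads to the nonnegative selfadjoint operator $\cL$ on $L^2(\mu)$ defined by the form
$$\cD(h)=\frac14\iiint B\,|\delta h|^2\,d\sigma d\mu d\mu_*,\qquad \delta h=h'+h'_*-h-h_* .$$
All quadratic forms below are taken on their maximal domains. They are closed by Fatou's lemma, and they are the increasing limits of their cutoff versions. The kernel of $\cL$ is spanned by $1,v_1,v_2,v_3,|v|^2$. We denote by $\fh$ its orthogonal complement and set
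$$\lambda=\inf\operatorname{spec}\big(\cL|_{\fh}\big),\qquad \Sigma=\inf\operatorname{spec}_{\rm ess}\cL\in[0,+\infty].$$
For cutoff hard potentials ($s=0$, $\gamma>0$), the theorem of Hilbert and Grad \cite{Grad} gives
\begin{equation}\label{grad}
\Sigma=\nu_0:=\inf_v\iint B\,d\sigma d\mu_*>0 .
\end{equation}
For Maxwellian molecules, $\cL$ was diagonalized by Wang Chang and Uhlenbeck \cite{WCU}. Its eigenvalues on radial functions are
\begin{equation}\label{radial}
\int_{|\theta|\le\pi/4}\beta(\theta)\big(1-\cos^{2k}\theta-\sin^{2k}\theta\big)d\theta,\qquad \beta(\theta)=2\pi|\sin2\theta|\,b(\cos2\theta),\quad k\ge 1.
\end{equation}
Lerner, Morimoto, Pravda-Starov and Xu \cite{LMPX1} showed that this radial part, like the linearized Kac operator, behaves after conjugation by $\mu^{1/2}$ as the fractional harmonic oscillator $(-\Delta_v+|v|^2/4)^s$. They treated non-radial functions in \cite{LMPX2}. The angular singularity therefore produces not only a fractional diffusion but also a confinement of strength $|v|^{2s}$. For general molecules the confinement has strength $|v|^{\gamma+2s}$, and in the non-cutoff case $\lambda>0$ exactly when $\gamma+2s\ge0$; see \cite{Pao,MS,GS,AMUXY}, and \cite{AHL} for symbolic estimates.

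\subsection{Kac's master equation}
Kac \cite{Kac} proposed to study the relaxation of the gas through a linear problem with many particles. For $N\ge2$, let $\PP_N$ be the uniform probability measure on the sphere
$$\mathcal S_N=\Big\{(v_1,\dots,v_N)\in\R^{3N}:\ \sum_i v_i=0,\ \sum_i|v_i|^2=3N\Big\},$$
and let $\E$ be the corresponding expectation. From now on $v_i$ denotes the velocity of the $i$-th particle. The particles are indistinguishable, so we work in the space $\mathcal H_N$ of symmetric functions in $L^2(\PP_N)$. The master operator is
\begin{equation}\label{master}
H_NF=\frac1N\sum_{i<j}\int_{\mathbb S^2}B(v_i-v_j,\sigma)\big(F-F^{ij}_\sigma\big)d\sigma ,
\end{equation}
where $F^{ij}_\sigma$ is $F$ evaluated after the collision of the particles $i$ and $j$. Writing $F'=F^{12}_\sigma$ and $B_{12}=B(v_1-v_2,\sigma)$, we define it by its form
$$\cE_N(F)=\frac{N-1}4\,\E\int_{\mathbb S^2}B_{12}\,|F'-F|^2d\sigma ,\qquad F\in\mathcal H_N .$$
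The mean field limit of $\partial_tF=-H_NF$ is the Boltzmann equation; see \cite{MM}. The spectral gap is
$$\Delta_N=\inf\big\{\cE_N(F):\ F\in\mathcal H_N,\ \|F\|=1,\ \E F=0\big\}.$$

Kac conjectured, for his one-dimensional model, that the gap stays bounded away from zero as $N\to\infty$. This was proved by Janvresse \cite{Jan}, and the gap of that model was computed by Carlen, Carvalho and Loss \cite{CCL03} and by Maslen \cite{Mas}. Three-dimensional Maxwellian molecules are treated in \cite{CCL03,CGL,Cap}. These works deal with collision rates that do not depend on the velocities, in which case $H_N$ preserves the degree of polynomials.

Carlen, Carvalho and Loss later obtained a uniform gap for velocity dependent rates. They first considered a one-dimensional model \cite{CCL14}, for which they also studied the gap eigenfunction and compared the gap with that of the linearized operator. They then proved in \cite{CCL20} that in three dimensions
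\begin{equation}\label{ccl}
\inf_{N\ge2}\Delta_N>0\qquad\text{when } B=|w|^\gamma\text{ and }0\le\gamma\le2 .
\end{equation}
This includes hard spheres. By comparison, it covers all our cross sections with $\gamma\ge0$.

Two questions remain. The first is whether Kac's conjecture holds for soft potentials, where the rate $|w|^\gamma$ of fast particles tends to zero. The second is whether the relaxation rates of the particle system are those of the Boltzmann equation. At equilibrium, the fluctuations of the empirical measure are governed by $\cL$ in the limit $N\to\infty$ (see \cite{McK,Uch}). This yields upper bounds for the eigenvalues of $H_N$. It does not exclude further slow modes, carried by functions that are far from any function of finitely many fluctuation fields. To our knowledge, even the limit of $\Delta_N$ had not been identified for any three-dimensional cross section with $\gamma\neq0$. We answer both questions here.

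\section{Main results}

\subsection{Main results for the spectrum of the master operator}
Let $\cF=\bigoplus_{k\ge0}\fh^{\otimes_sk}$ be the symmetric Fock space over $\fh$. Let
$$H_\infty=d\Gamma(\cL)$$
be the second quantization of $\cL$, which acts on $\fh^{\otimes_sk}$ as the sum of $k$ copies of $\cL$, and let $\cE_\infty$ be its form. The notation is recalled in Section~\ref{sec:fock}. Suppose that $\lambda>0$, and let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $\cL|_\fh$ below $\Sigma$, repeated according to multiplicity. The spectrum of $H_\infty$ below $\Sigma$ then consists of the finite sums
\begin{equation}\label{sums}
\sum_jn_j\lambda_j<\Sigma,\qquad n_j\in\{0,1,2,\dots\},
\end{equation}
each sequence $(n_j)$ being counted once. For a nonnegative operator $H$, we denote by $E_0(H)\le E_1(H)\le\dots$ its min-max values. Thus $E_0(H_N)=0$ and $E_1(H_N)=\Delta_N$.

\begin{theorem}\label{th1}
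Assume \eqref{kernel}, \eqref{angular} and $\gamma+2s>0$. Then, for every $k\ge0$,
$$\lim_{N\to\infty}E_k(H_N)=E_k(H_\infty).$$
In particular, $\Delta_N$ converges to the spectral gap $\lambda>0$ of the linearized Boltzmann operator.
\end{theorem}

\noindent
The theorem applies to hard spheres and to all inverse power potentials with $r>2$. In the non-cutoff case $\Sigma=+\infty$ (Lemma~\ref{lem:ess}), so that it describes the spectrum of $H_N$ in every bounded interval. For hard spheres it describes the spectrum below $\nu_0$.

\begin{corollary}\label{cor}
Assume $\gamma+2s>0$, and let $E\in(0,\Sigma)$ differ from all the sums \eqref{sums}. For $N$ large, the spectrum of $H_N$ in $[0,E]$ consists of finitely many eigenvalues. Their total multiplicity is the number of sequences $(n_j)$ with $\sum n_j\lambda_j<E$, and they converge to these sums.
\end{corollary}

\noindent
For Maxwellian molecules, the eigenvalues \eqref{radial} studied in \cite{LMPX1} are thus among the elementary excitation energies of the $N$-particle gas. The next result concerns the eigenfunctions. For $\phi\in L^2(\mu)$ with mean zero and $n\le N$, we set
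$$\xi_n(\phi)=\frac1{\sqrt n}\sum_{i=1}^n\phi(v_i).$$
For real $\phi\in\fh$, the function $e_{\phi,N}=e^{i\xi_N(\phi)}\in\mathcal H_N$ is the counterpart of the coherent state $e_\phi\in\cF$ defined in \eqref{coh}. As in \cite{KS}, we say that a bounded sequence $F_N\in\mathcal H_N$ \emph{converges weakly} to $F\in\cF$, and write $F_N\rightharpoonup F$, if
$$\langle F_N,e_{\phi,N}\rangle\to\langle F,e_\phi\rangle\quad\text{for all real }\phi\in\fh .$$
It \emph{converges strongly} if moreover $\|F_N\|\to\|F\|$.

\begin{theorem}\label{th2}
Assume $\gamma+2s>0$ and $E_k(H_\infty)<\Sigma$. For $N$ large, let $F_N^0,\dots,F^k_N$ be orthonormal eigenfunctions of $H_N$ for the eigenvalues $E_0(H_N),\dots,E_k(H_N)$. Every subsequence has a further subsequence along which they converge strongly to orthonormal eigenvectors of $H_\infty$. In particular, if $\lambda<\Sigma$ and $F_N$ is a normalized eigenfunction for $\Delta_N$, then
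$$\inf\big\{\|F_N-\xi_N(\phi)\|:\ \cL\phi=\lambda\phi\big\}\longrightarrow0 .$$
\end{theorem}

\subsection{Main results for the spectral gap}
We now drop the condition $\gamma+2s>0$.

\begin{theorem}\label{th3}
Assume \eqref{kernel} and \eqref{angular}. There are constants $c,C>0$, depending only on $B$, such that
$$c\,N^{\frac12\min(\gamma+2s,\,0)}\le\Delta_N\le C\,N^{\frac12\min(\gamma+2s,\,0)},\qquad N\ge2 .$$
In particular, $\inf_N\Delta_N>0$ if and only if $\gamma+2s\ge0$.
\end{theorem}

\noindent
For the potential $|x|^{-r}$ we have $\gamma+2s=1-2/r$. Kac's conjecture therefore holds exactly when $r\ge2$, and $\Delta_N\approx N^{1/2-1/r}$ when $1<r<2$. In the range $2\le r<4$ the potential is soft. There the uniform gap is due to the confinement created by grazing collisions, and it disappears under an angular cutoff.

These statements have some limitations. They concern symmetric functions only. The proof is by compactness, and gives neither a rate in Theorem~\ref{th1} nor a value for $c$. On the critical line $\gamma+2s=0$ we prove that the gap is uniform, but we do not identify its limit.

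The main difficulty is that the velocities are not independent under $\PP_N$. We integrate out $\eps N$ particles, which then act as a reservoir. The spectral gap of this small subsystem shows that a function of low energy is almost unchanged by the operation. It also shows that the resulting function, regarded as a function of independent Gaussian variables, contains a bounded number of excitations. It can then be studied in Fock space. The subsystems need only have a gap comparable to the energy of the function. This holds for a minimal counterexample to Kac's conjecture, so the same argument proves the conjecture.

Conditioning on subsystems is also the basis of the inductions in \cite{Jan,CCL03,CCL20}; here it is used to obtain compactness. The passage to Fock space and the localization in the number of excitations are borrowed from the theory of mean field Bose gases \cite{Sei,LNSS}. From \eqref{ccl} we use only the positivity of $\Delta_N$ for each fixed $N$.

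The article is organized as follows. Section~\ref{sec:proof} contains the upper bound on the min-max values, an estimate on fast particles, the reservoir construction, the lower bound, and then the proofs of the theorems. The appendix in Section~\ref{sec:app} gathers an estimate on the essential spectrum of truncated operators, the equivalence of ensembles, and some formulas in Fock space.

\section{Proof of the results}\label{sec:proof}

We write $\kappa=\gamma+2s$. We denote by $L^2_0$ the space of functions of mean zero in $L^2(\mu)$, and set
$$\iota(v)=\Big(v,\frac{|v|^2-3}{\sqrt6}\Big)\in\R^4,\qquad X_n=\xi_n(\iota).$$
The components of $\iota$ form an orthonormal basis of $L^2_0\ominus\fh$, and $X_N=0$ on $\mathcal S_N$. A \emph{truncation} is a cross section $\wt B$, depending only on $|w|$ and $\theta$, such that
$$0\le\wt B\le B,\qquad \sup_w\int\wt B\,d\sigma<\infty .$$
The objects associated with $\wt B$ carry a tilde. In particular $\wt\cL$ is a bounded operator, and $\wt\Sigma$ is the bottom of its essential spectrum.

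\subsection{The upper bound}
By Lemma~\ref{lem:ens}(ii) and \eqref{cohform}, for real $\phi,\psi\in\fh$,
\begin{equation}\label{gram}
\langle e_{\phi,N},e_{\psi,N}\rangle\to\langle e_\phi,e_\psi\rangle,\qquad\|e_{\phi,N}-e_{\psi,N}\|\le C\|\phi-\psi\| .
\end{equation}
The vectors $e_\phi$ are total in $\cF$ and $\fh$ is separable. It follows that every bounded sequence $F_N$ has a weakly convergent subsequence, and that $\|F\|\le\liminf\|F_N\|$ for the limit. It also follows that the scalar product of a strongly convergent sequence with a weakly convergent one passes to the limit.

\begin{lemma}\label{lem:upper}
For every $k$, we have $\limsup_NE_k(H_N)\le E_k(H_\infty)$.
\end{lemma}

\begin{proof}
Let $\phi,\psi\in\fh$ be real and in the domain of $\cD$. Then
$$\cE_N(e_{\phi,N},e_{\psi,N})=\E\Big[e^{i\xi_N(\phi-\psi)}\,\frac1{4N^2}\sum_{j\ne l}q_N(v_j,v_l)\Big],$$
where
$$q_N=N\int B\,\big(e^{i\delta\phi/\sqrt N}-1\big)\big(e^{-i\delta\psi/\sqrt N}-1\big)d\sigma .$$
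By dominated convergence, $q_N\to\int B\,\delta\phi\,\delta\psi\,d\sigma$ in $L^1(\mu\otimes\mu)$. Lemma~\ref{lem:ens}(i)--(iii) and \eqref{cohform} give
$$\cE_N(e_{\phi,N},e_{\psi,N})\to\cD(\phi,\psi)\,e^{-\|\phi-\psi\|^2/2}=\cE_\infty(e_\phi,e_\psi).$$
These vectors $e_\phi$ span a form core of $H_\infty$. The lemma follows from \eqref{gram} and the min-max principle.
\end{proof}

\subsection{Estimates on the fast particles}
A function of bounded energy might be concentrated on configurations where a few particles carry a large part of the kinetic energy. The next lemma controls this. It is the place where the confinement $|v|^{\gamma+2s}$ appears for finite $N$.

\begin{lemma}\label{lem:fast}
Assume $\kappa\ge0$. There is a constant $C$ such that, for all $F\in\mathcal H_N$ with $\|F\|=1$, all $L,R\ge1$ and $1\le n\le N$,
\begin{align}
\E\big[|F|^2\min(|v_1|^4,L)\big]&\le C+C\,L^{1-\kappa/4}N^{-1}\cE_N(F),\label{fourth}\\
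\E\big[|F|^2\un_{|X_n|\ge R}\big]&\le CR^{-1}+C\,(RN)^{-\kappa/4}\cE_N(F).\label{tight}
\end{align}
\end{lemma}

\begin{proof}
Let $\varphi(v)=\min(|v|^4,L)$, let $I$ be the left-hand side of \eqref{fourth}, and let $w=v_1-v_2$. For $|w|\ge900$, let $p(w,\sigma)$ be the probability density on $\mathbb S^2$ proportional to $B\un_{200/|w|\le\theta\le\pi/4}$. By \eqref{angular}, we have $p\le C|w|^{-\kappa}B$. We multiply the inequality $|F|^2\le2|F'|^2+2|F'-F|^2$ by
$$\Xi=p(w,\sigma)\,\varphi(v_1)\,\un_{|v_1|\ge1000}\,\un_{|v_2|\le3}$$
and integrate with respect to $\PP_N\otimes d\sigma$.

On $\mathcal S_N$, at least $2N/3$ particles have a speed at most $3$. Since $|F|^2$ is symmetric, the left-hand side is at least $\frac23(I-1000^4)$.

In the term containing $|F'|^2$ we use the collision involution. This term becomes
$$2\,\E\Big[|F|^2\int p\,\varphi(v_1')\,\un_{|v_1'|\ge1000}\,\un_{|v_2'|\le3}\,d\sigma\Big].$$
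On the support of the integrand, \eqref{geom} gives
$$|v_2|\ge\frac{|w|\theta}\pi-3\ge50,\qquad |v_1'|\le|w|+3\le2\Big(|w|\cos\frac\theta2-3\Big)\le2|v_1| .$$
At most $3N/2500$ particles have a speed at least $50$. By symmetry, this term is at most $2\cdot16\cdot\frac6{2500}\,I\le\frac13I$.

Finally, $|w|\approx|v_1|$ on the support of $\Xi$, and $0\le\kappa<4$. Hence $\Xi\le CL^{1-\kappa/4}B_{12}$, and the last term is at most $CL^{1-\kappa/4}N^{-1}\cE_N(F)$. This proves \eqref{fourth}.

Let $m_4=N^{-1}\sum_i|v_i|^4$. If $m_4\ge R$, then $N^{-1}\sum_i\min(|v_i|^4,RN)\ge R$. By Markov's inequality and \eqref{fourth} with $L=RN$, the quantity $\E[|F|^2\un_{m_4\ge R}]$ is bounded by the right-hand side of \eqref{tight}. Next, since $\sum_i\iota(v_i)=0$, the average of $|X_n|^2$ over all permutations of the particles is at most $N^{-1}\sum_i|\iota(v_i)|^2\le C(1+m_4)$. Therefore $\E[|F|^2\un_{m_4<R}\un_{|X_n|\ge R}]\le C/R$.
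\end{proof}

\subsection{Integrating out a reservoir}
We first note that
\begin{equation}\label{pos}
\Delta_N>0\quad\text{for each fixed }N\ge2 .
\end{equation}
Indeed, $|w|^2\le6N$ on $\mathcal S_N$, so that $B\ge c_N|w|^{\max(\gamma,0)}$ for $\theta\le\pi/2$. A symmetric function takes the same value after the collisions with parameters $\sigma$ and $-\sigma$. Hence \eqref{pos} follows from \eqref{ccl}.

In this section and the next one, $N$ tends to infinity along some sequence, and the functions $F_N\in\mathcal H_N$ satisfy
\begin{equation}\label{H}
\begin{gathered}
\kappa\ge0,\qquad\|F_N\|=1,\qquad F_N\rightharpoonup F,\qquad \cE_N(F_N)\le C_0\min_{2\le m\le N}\Delta_m,\\
\text{and}\quad\cE_N(F_N)\to0\ \text{ if }\kappa=0 .
\end{gathered}
\end{equation}
In particular, $\cE_N(F_N)$ is bounded. We use the notation of Section~\ref{sec:fock}. Thus $\fn$ is the number operator, $U_n$ is the isometry from the symmetric functions in $L^2(\mu^{\otimes n})$ into the Fock space
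$$\cF(L^2_0)=L^2(\R^4,\mathfrak g)\otimes\cF,$$
$\mathfrak g$ is the standard Gaussian measure on $\R^4$, and $\wt K_n$ is the operator \eqref{master} with cross section $\wt B$ acting in $L^2(\mu^{\otimes n})$.

\begin{lemma}\label{lem:res}
Assume \eqref{H} and let $0<\eps<1/4$. Along a subsequence, there exist integers $n=n_N$ with $n/N\to t\in[1-2\eps,1-\eps]$, a function $\Omega\in L^2(\mathfrak g)$ with $1-\eps\le\|\Omega\|^2\le1$, and a bounded sequence of symmetric functions $\Psi_N\in L^2(\mu^{\otimes n})$, such that:
\begin{itemize}
\item[(a)] $\liminf\|\Psi_N\|^2\ge1-(1+2C_0)\eps$;
\item[(b)] $\langle\wt K_n\Psi_N,\Psi_N\rangle\le\cE_N(F_N)+o(1)$ for every truncation $\wt B$;
\item[(c)] $\sup_N\langle\fn\, U_n\Psi_N,U_n\Psi_N\rangle<\infty$;
\item[(d)] $U_n\Psi_N$ converges weakly to $\Omega\otimes t^{\fn/2}F$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\eps$ and $C_0$.

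\emph{Choice of $n$.} For a set $A$ of at least two particles, let $\bar v_A$ be their mean velocity and
$$T_A=\frac1{3|A|}\sum_{i\in A}|v_i-\bar v_A|^2$$
their temperature. Both are functions of the other velocities $v_{A^c}$. Given $v_{A^c}$, the vector $T_A^{-1/2}(v_i-\bar v_A)_{i\in A}$ is uniformly distributed on $\mathcal S_{|A|}$, and $F_N$ is a symmetric function of it. We apply the definition of $\Delta_{|A|}$ conditionally on $v_{A^c}$, and use the homogeneity of $B$. This gives
\begin{equation}\label{sub}
\E\Big[T_A^{\gamma/2}\,\big|F_N-\E[F_N\,|\,v_{A^c}]\big|^2\Big]\le\frac{|A|-1}{N-1}\,\frac{\cE_N(F_N)}{\Delta_{|A|}}\le C_0\frac{|A|}N .
\end{equation}

Set $G_j=\E[F_N\,|\,v_1,\dots,v_j]$ and $m=\lfloor\eps N\rfloor$, and let $A$ consist of the last $2m$ particles. The increments of the martingale $(G_j)_{j\geq N-2m}$ are orthogonal conditionally on $v_{A^c}$. By \eqref{sub},
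$$\sum_{N-2m<j\le N-m}\E\big[T_A^{\gamma/2}|G_j-G_{j-1}|^2\big]\le2\eps C_0 .$$
Hence there is an index $n\in(N-2m,N-m]$ whose term is at most $C/N$. We extract a subsequence along which $n/N\to t$.

By \eqref{tight} and \eqref{H}, we can fix $R\ge2$ such that
\begin{equation}\label{R}
\limsup_N\E\big[|F_N|^2\un_{|X_n|\ge R-1}\big]\le\eps,\qquad\int_{|X|\ge R-1}\rho\,d\mathfrak g\le\eps,
\end{equation}
where $\rho$ is the function \eqref{rho}. On the event $\{|X_n|\le R\}$, the temperature of the last $N-n$ particles is $1+O(N^{-1/2})$. The quantity $|A|T_A$ increases with the set $A$ and is at most $N$. On this event we thus have $1/4\le T_A\le N/(2m)$ for $N$ large, so that
\begin{equation}\label{incr}
\E\big[\un_{|X_n|\le R}\,|G_n-G_{n-1}|^2\big]\le C/N .
\end{equation}

\emph{Definition of $\Psi_N$.} Let $0\le\chi\le1$ be a smooth function on $\R^4$, equal to $1$ for $|X|\le R-1$ and to $0$ for $|X|\ge R$. We set
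$$\Omega=\chi\sqrt\rho,\qquad\Psi_N=\Omega(X_n)\,G_n .$$
The bounds on $\|\Omega\|$ follow from \eqref{R}. Let $\rho_n$ be the density of the law of $(v_1,\dots,v_n)$ with respect to $\mu^{\otimes n}$. By Lemma~\ref{lem:ens}(i), we have $\rho_n/\rho(X_n)\to1$ uniformly on $\{|X_n|\le R\}$.

\emph{Proof of \textup{(a)}.} Since $\chi(X_n)$ depends only on $v_1,\dots,v_n$,
$$\|\Psi_N\|^2+o(1)=\E\big[\chi(X_n)^2|G_n|^2\big]=\E\big[\chi(X_n)^2|F_N|^2\big]-\E\big[\chi(X_n)^2|F_N-G_n|^2\big].$$
By \eqref{sub} for the last $N-n$ particles, the last expectation is at most $2\eps C_0+o(1)$. We conclude with \eqref{R}.

\emph{Proof of \textup{(b)}.} A collision of the particles $1$ and $2$ changes neither $X_n$ nor the conditional law of the last $N-n$ particles. Therefore $G_n'=\E[F_N'\,|\,v_1,\dots,v_n]$, and Jensen's inequality gives
$$\langle\wt K_n\Psi_N,\Psi_N\rangle\le(1+o(1))\frac{n-1}4\,\E\int B_{12}|G_n'-G_n|^2d\sigma\le(1+o(1))\,\cE_N(F_N).$$

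\emph{Proof of \textup{(c)}.} Let $Y=X_n-\iota(v_n)/\sqrt n$ and $Z=\Omega(Y)G_{n-1}$. These do not depend on $v_n$. By \eqref{number}, it is enough to show that
$$n\int|\Psi_N-Z|^2d\mu^{\otimes n}\le C .$$
The density $\rho_{n-1}$ is bounded below on $\{|Y|\le R+1\}$. Hence
\begin{equation}\label{Gn1}
\int\un_{|Y|\le R+1}|G_{n-1}|^2d\mu^{\otimes(n-1)}\le C .
\end{equation}
On the set $\{|\iota(v_n)|\le\sqrt n\}$, since $\Omega$ is Lipschitz,
$$|\Psi_N-Z|\le\Omega(X_n)\,|G_n-G_{n-1}|+\frac{C|\iota(v_n)|}{\sqrt n}\,\un_{|Y|\le R+1}|G_{n-1}| .$$
The contribution of this set is bounded, by \eqref{incr} and \eqref{Gn1}. On the complementary set we estimate $Z$ and $\Psi_N$ separately. For $Z$, we use \eqref{Gn1} and $n\,\mu(|\iota|>\sqrt n)\le4$. For $\Psi_N$, Jensen's inequality and \eqref{fourth} give
$$n\int\un_{|\iota(v_n)|>\sqrt n}|\Psi_N|^2d\mu^{\otimes n}\le Cn\,\E\big[|F_N|^2\un_{|\iota(v_n)|>\sqrt n}\big]\le C\,\E\big[|F_N|^2\min(|v_1|^4,N)\big]\le C .$$

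\emph{Proof of \textup{(d)}.} Let $\phi=a\cdot\iota+\phi_\perp$, with $a\in\R^4$ and $\phi_\perp\in\fh$ real. We denote by $\operatorname{Sym}$ the average over the permutations of the $N$ particles. Since $F_N$ is symmetric,
$$\langle\Psi_N,e^{i\xi_n(\phi)}\rangle=\E\Big[F_N\operatorname{Sym}\Big(\frac\Omega\rho(X_n)\,e^{-ia\cdot X_n-i\xi_n(\phi_\perp)}\Big)\Big]+o(1).$$
We apply Lemma~\ref{lem:ens}(iv) with $\psi=(\iota,\phi_\perp)$. Recall that $\xi_N(\iota)=0$, and that $\rho\,\mathfrak g$ is the centered Gaussian law with covariance $(1-t)I$. The symmetrized function is bounded, and it differs from
$$\Big(\int\Omega(X)e^{-ia\cdot X}d\mathfrak g\Big)\,e^{-(1-t)\|\phi_\perp\|^2/2}\,e^{-i\sqrt t\,\xi_N(\phi_\perp)}$$
by a term tending to zero in probability, hence in $L^2(\PP_N)$. By the weak convergence of $F_N$ and \eqref{mehler},
$$\langle\Psi_N,e^{i\xi_n(\phi)}\rangle\to\langle\Omega,e^{ia\cdot X}\rangle\,\langle F,t^{\fn/2}e_{\phi_\perp}\rangle=\langle\Omega\otimes t^{\fn/2}F,e_\phi\rangle .$$
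By Lemma~\ref{lem:fock}(iii), $U_ne^{i\xi_n(\phi)}\to e_\phi$ in norm. Since these vectors are total in $\cF(L^2_0)$, (d) follows.
\end{proof}

\subsection{The lower bound}
The following proposition states that any mass lost in the weak limit costs at least the bottom of the essential spectrum.

\begin{proposition}\label{prop:lower}
Assume \eqref{H}. Let $\Lambda\ge0$ be such that $\Lambda<\wt\Sigma$ for some truncation $\wt B$. Then
\begin{equation}\label{lower}
\liminf\cE_N(F_N)\ge\cE_\infty(F)+\Lambda\big(1-\|F\|^2\big).
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\cE_N(F_N)$ converges, and then extract subsequences freely. Fix $\eps$ and apply Lemma~\ref{lem:res}. Let $\Psi_N^{(k)}$ be the component of degree $k$ in the decomposition \eqref{hoeff}. By (c),
$$\sum_kk\,\|\Psi_N^{(k)}\|^2\le C .$$
Given an integer $K\geq1$, there is therefore $k_0\in[K,2K]$ such that
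$$k_0\|\Psi_N^{(k_0)}\|^2+(k_0+1)\|\Psi_N^{(k_0+1)}\|^2\le C/K .$$
After extraction, $k_0$ does not depend on $N$. Here and below, $C$ is independent of $N$ and $K$.

Let $\Phi_N=\sum_{k\le k_0}\Psi_N^{(k)}$, so that $\|\Psi_N-\Phi_N\|^2\le C/K$. By Lemma~\ref{lem:fock}(i), the only coupling between $\Phi_N$ and $\Psi_N-\Phi_N$ is the one between the degrees $k_0$ and $k_0+1$. It is $O(1/K)$, by the Cauchy--Schwarz inequality for the nonnegative operator $\wt K_n$. Using (b) and Lemma~\ref{lem:fock}(ii), we obtain
\begin{equation}\label{step}
\cE_N(F_N)\ge\big\langle d\Gamma(\wt\cL)U_n\Phi_N,U_n\Phi_N\big\rangle-C/K-o(1).
\end{equation}

On the subspace $\{\fn\le k_0\}$ of $\cF(L^2_0)$, the operator $d\Gamma(\wt\cL)$ is bounded. The spectral subspace $V$ of $\wt\cL|_{L^2_0}$ for $[0,\Lambda]$ is finite dimensional, and $\wt\cL\ge0$. Therefore $d\Gamma(\wt\cL)\ge\Lambda$ on the orthogonal complement of the finite dimensional invariant subspace $\bigoplus_{k\le k_0}V^{\otimes_sk}$.

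By (d), $U_n\Phi_N$ converges weakly to
$$\Phi=\un_{\fn\le k_0}\big(\Omega\otimes t^{\fn/2}F\big),\qquad\|\Phi\|\le\|F\| .$$
We expand the quadratic form in \eqref{step} around $\Phi$. The difference $U_n\Phi_N-\Phi$ tends weakly to zero, so that
$$\liminf\big\langle d\Gamma(\wt\cL)U_n\Phi_N,U_n\Phi_N\big\rangle\ge\big\langle d\Gamma(\wt\cL)\Phi,\Phi\big\rangle+\Lambda\big(\liminf\|\Phi_N\|^2-\|\Phi\|^2\big).$$
We insert this in \eqref{step}, use (a), and let $K\to\infty$. Since $\wt\cL$ annihilates $\iota$ and preserves $\fh$, we get
$$\lim\cE_N(F_N)\ge(1-\eps)\,\wt\cE_\infty\big((1-2\eps)^{\fn/2}F\big)+\Lambda\big(1-(1+2C_0)\eps-\|F\|^2\big).$$
Letting $\eps\to0$ gives \eqref{lower} with $\wt\cE_\infty$ in place of $\cE_\infty$. Finally, we replace $\wt B$ by $\max(\wt B,\min(B,j))$, which does not decrease $\wt\Sigma$. As $j\to\infty$, \eqref{lower} follows by monotone convergence.
\end{proof}

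\subsection{Proof of the results for the spectral gap}

\begin{proof}[Proof of Theorem~\ref{th3}]
\emph{The case $\kappa\ge0$.} The upper bound follows from Lemma~\ref{lem:upper}. By Lemma~\ref{lem:ess}, there exist a truncation and a number $\Lambda$ with $0<\Lambda<\wt\Sigma\le\Sigma$. Since $\cL$ is injective on $\fh$, this implies $\lambda>0$.

Suppose that $\inf_N\Delta_N=0$. By \eqref{pos}, there is a sequence $N\to\infty$ along which
$$\Delta_N=\min_{2\le m\le N}\Delta_m\longrightarrow0 .$$
Choose $F_N\in\mathcal H_N$ with $\|F_N\|=1$, $\E F_N=0$ and $\cE_N(F_N)\le2\Delta_N$. After extraction, \eqref{H} holds with $C_0=2$. The limit $F$ is orthogonal to the vacuum $e_0$, so that $\cE_\infty(F)\ge\lambda\|F\|^2$. Proposition~\ref{prop:lower} gives
$$0\ge\lambda\|F\|^2+\Lambda(1-\|F\|^2)\ge\min(\lambda,\Lambda)>0,$$
which is a contradiction.

\emph{The case $\kappa<0$, lower bound.} On $\mathcal S_N$ we have $|w|^\gamma\ge(6N)^{\kappa/2}|w|^{-2s}$. The cross section $|w|^{-2s}b(\cos\theta)$ is covered by the previous case. Hence $\Delta_N\ge cN^{\kappa/2}$.

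\emph{The case $\kappa<0$, upper bound.} We may assume that $N$ is large. Let
$$F=\sum_ih(v_i),\qquad h(v)=\big(1-\big||v|^2-2N\big|\big)_+ ,$$
and let $J$ be the event $\{||v_1|^2-2N|\le1\}$. The density of $v_1$ is proportional to
$$\Big(1-\frac{|v_1|^2}{3N-3}\Big)_+^{(3N-8)/2},$$
and it varies by a bounded factor on $J$. Therefore $\|F\|^2\ge N\,\E h(v_1)^2\ge cN\,\PP_N(J)$. Since $\E|v_1|^4\le C$, we have $\PP_N(F\ne0)\le C/N$. The variance of $F$ is thus at least $\frac12\|F\|^2$.

By \eqref{geom} and the conservation of energy,
$$\big||v_1'|^2-|v_1|^2\big|\le2|v_2||w|\theta+|w|^2\theta^2 .$$
Hence $|h(v_1')-h(v_1)|\le\min(1,3\langle v_2\rangle|w|\theta)$, where $\langle v\rangle=(1+|v|^2)^{1/2}$. This difference vanishes unless $J$ holds before or after the collision. On $J$ we have $|v_2|^2\le N+1$, so that $|w|\approx\sqrt N$. Using the collision involution and \eqref{angular}, we obtain
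$$\cE_N(F)\le CN\,\E\Big[\un_J\int B_{12}\min\big(1,\langle v_2\rangle^2|w|^2\theta^2\big)d\sigma\Big]\le CN^{1+\kappa/2}\,\E\big[\un_J\langle v_2\rangle^{2s}\big].$$
Since $\E[\,|v_2|^2\,|\,v_1]\le6$, the right-hand side is at most $CN^{1+\kappa/2}\,\PP_N(J)$. This gives $\Delta_N\le CN^{\kappa/2}$.
\end{proof}

\subsection{Proof of the results for the spectrum}
We now assume that $\kappa>0$. By Theorem~\ref{th3}, every weakly convergent sequence of unit vectors with bounded energy satisfies \eqref{H}. By Lemma~\ref{lem:ess}, the inequality \eqref{lower} then holds for every $\Lambda\in[0,\Sigma)$. We also have $E_k(H_\infty)\le\Sigma$ for all $k$, because $H_\infty$ coincides with $\cL$ on $\fh$.

\begin{proof}[Proof of Theorem~\ref{th1} and Corollary~\ref{cor}]
In view of Lemma~\ref{lem:upper}, we have to exclude that, along a subsequence,
$$E_k(H_N)<\Lambda_1<\Lambda<E_k(H_\infty).$$
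In that case there would be orthonormal functions $F^0_N,\dots,F^k_N$ on whose span $\cE_N\le\Lambda_1\|\cdot\|^2$. We may assume that each of them converges weakly. The spectral subspace of $H_\infty$ for $[0,\Lambda]$ has dimension at most $k$. Hence some linear combination $F_N$ of the $F_N^j$, with fixed coefficients and norm one, has a weak limit $F$ orthogonal to that subspace. Then $\cE_\infty(F)\ge\Lambda\|F\|^2$, and \eqref{lower} gives $\Lambda_1\ge\Lambda$. This contradiction proves the theorem.

For the corollary, let $k$ be the number of sequences $(n_j)$ with $\sum n_j\lambda_j<E$. Then $E_{k-1}(H_\infty)<E<E_k(H_\infty)$, and the same inequalities hold for $H_N$ when $N$ is large. The min-max principle gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
The eigenfunctions exist for $N$ large by Corollary~\ref{cor}. Write $E_j=E_j(H_\infty)$ and fix $\Lambda\in(E_k,\Sigma)$. After extraction, $F_N^j\rightharpoonup F^j$ for all $j\le k$.

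Suppose that $F_N^0,\dots,F_N^{j-1}$ converge strongly to eigenvectors for $E_0,\dots,E_{j-1}$. Then $F^j$ is orthogonal to these eigenvectors, so that $\cE_\infty(F^j)\ge E_j\|F^j\|^2$. By Theorem~\ref{th1} and \eqref{lower},
$$E_j\ge\cE_\infty(F^j)+\Lambda(1-\|F^j\|^2)\ge E_j+(\Lambda-E_j)(1-\|F^j\|^2).$$
Hence $\|F^j\|=1$ and $\cE_\infty(F^j)=E_j$. Thus $F^j$ is an eigenvector, and the first statement follows by induction.

The eigenvectors of $H_\infty$ for $\lambda$ are the eigenfunctions $\phi\in\fh\subset\cF$ of $\cL$. It remains to check that $\xi_N(\phi)$ converges strongly to $\phi$, and we may assume that $\phi$ is real. By the uniform integrability in Lemma~\ref{lem:ens}(ii), $(e_{\tau\phi,N}-1)/(i\tau)$ tends to $\xi_N(\phi)$ in norm as $\tau\to0$, uniformly for large $N$. Moreover $(e_{\tau\phi}-e_0)/(i\tau)\to\phi$ in $\cF$. We conclude with \eqref{gram}.
\end{proof}

\section{Appendix}\label{sec:app}

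\subsection{The essential spectrum of the truncated operators}

\begin{lemma}\label{lem:ess}
If $\gamma+2s>0$, the supremum of $\wt\Sigma$ over all truncations is $\Sigma$, and $\Sigma=+\infty$ when $s>0$. If $\gamma+2s=0$, some truncation satisfies $\wt\Sigma>0$.
\end{lemma}

\begin{proof}
We always have $\wt\Sigma\le\Sigma$. Let $\bar r=\sup_w\int\wt Bd\sigma$ and $\wt\nu(v)=\iint\wt B\,d\sigma d\mu_*$. We claim that, for every $K>0$,
\begin{equation}\label{ess}
\wt\Sigma\ge\inf\wt\nu-6\bar r\,\mu\big(|v|\ge K/10\big)^{1/2}-3\limsup_{|w|\to\infty}\int_{|w|\theta\le K}\wt B\,d\sigma .
\end{equation}
The form $\wt\cD(h)$ is the sum of $\int\wt\nu|h|^2d\mu$ and of three terms
$$\pm\iiint\wt B\,h(u)\overline{h(v)}\,d\sigma d\mu d\mu_*,\qquad u\in\{v_*,v',v_*'\}.$$
Let $\hat u$ be the partner of $u$, that is $v$, $v'_*$ or $v'$ respectively. By the symmetries of the collision, the pairs $(u,\hat u)$ and $(v,v_*)$ have the same distribution under the measure $\wt B\,d\sigma d\mu d\mu_*$. By the Cauchy--Schwarz inequality, each of the regions $|v_*|\ge K/10$ and $|\hat u|\ge K/10$ contributes at most $\bar r\,\mu(|v|\ge K/10)^{1/2}\|h\|^2$.

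In the remaining region, \eqref{geom} gives $|w|\theta/\pi\le|v_*-\hat u|\le K/5$, hence $|w|\theta\le K$. The part where $|w|\ge R$ contributes at most
$$\|h\|^2\sup_{|w|\ge R}\int_{|w|\theta\le K}\wt B\,d\sigma .$$
In the part where $|w|<R$, all four velocities are bounded. We show that this part defines a compact operator. The portion where $\wt B\ge j$ or $|w|\le1/j$ has a norm tending to zero as $j\to\infty$, because $\mu$ has a bounded density and $\wt B$ is integrable on $\{|w|<R\}\times\mathbb S^2$. For the rest we use Carleman's formula
$$\int_{\mathbb S^2}g(v')\,d\sigma=\int_{\mathbb S^2}g(v_*')\,d\sigma=\frac4{|w|}\int_{\R^3}g(u)\,\delta_0\big((u-v)\cdot(u-v_*)\big)\,du .$$
After integration in $v_*$ over a ball, it shows that the integral kernel is bounded by $C_j/|u-v|$ on a bounded set. The operator is thus Hilbert--Schmidt. Weyl's criterion now gives \eqref{ess}, on letting $R\to\infty$.

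\emph{The case $s>0$, $\gamma+2s>0$.} Given $\bar r>0$, take $\wt B=B\un_{\theta\ge\theta(w)}$, where $\theta(w)$ is chosen so that $\int\wt Bd\sigma=\bar r$. Then $\wt\nu=\bar r$. Since
$$\int_{\theta\ge K/|w|}B\,d\sigma\ge c_K|w|^{\gamma+2s}\to\infty,$$
the last term in \eqref{ess} vanishes for every $K$. Hence $\wt\Sigma\ge\bar r$, and $\bar r$ is arbitrary.

\emph{The case $s=0$, $\gamma\ge0$.} Take $\wt B=\min(B,j)$. The last term in \eqref{ess} vanishes again, so that $\wt\Sigma\ge\inf\wt\nu>0$. If $\gamma>0$, then as $j\to\infty$ the function $\wt\nu$ increases locally uniformly to $\iint B\,d\sigma d\mu_*$, and $\wt\nu(v)\ge c\min(|v|^\gamma,j)$. Therefore $\inf\wt\nu\to\nu_0$, which equals $\Sigma$ by \eqref{grad}.

\emph{The case $s>0$, $\gamma=-2s$.} For $K\ge1$, take $\wt B=B\un_{|w|\ge1}\un_{\theta\ge\min(K/|w|,\pi/4)}$. Then $\bar r\le C$ and $\wt\nu\ge cK^{-2s}$, with constants independent of $K$. By \eqref{ess}, $\wt\Sigma\ge cK^{-2s}-Ce^{-cK^2}$, which is positive for $K$ large.
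\end{proof}

\subsection{Equivalence of ensembles}
The measure $\PP_N$ is the law of $N$ independent variables of law $\mu$ conditioned on $X_N=0$. Under $\mu^{\otimes m}$, the variables $\sum v_i$ and $\sum|v_i-\bar v|^2$ are independent. The first is Gaussian, and the second has the $\chi^2$ law with $3m-3$ degrees of freedom. For $m\ge2$, the sum $\sum_{i\le m}\iota(v_i)$ therefore has a bounded continuous density $g_m$. By the local limit theorem for densities \cite[Theorem 19.1]{BR}, $m^2g_m(\sqrt m\,\cdot)$ converges uniformly to the density of $\mathfrak g$. For $n\le N-2$, the law of $(v_1,\dots,v_n)$ under $\PP_N$ has the density
\begin{equation}\label{rhon}
\rho_n=\frac{g_{N-n}(-\sqrt n\,X_n)}{g_N(0)}
\end{equation}
with respect to $\mu^{\otimes n}$. For $0<t<1$ we set
\begin{equation}\label{rho}
\rho(X)=\frac1{(1-t)^2}\exp\Big(-\frac{t|X|^2}{2(1-t)}\Big),\qquad X\in\R^4 .
\end{equation}

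\begin{lemma}\label{lem:ens}
The following statements hold as $N\to\infty$.
\begin{itemize}
\item[(i)] The densities $\rho_n$, $n\le2N/3$, are uniformly bounded, and $\rho_n\to1$ pointwise for fixed $n$. If $n/N\to t\in(0,1)$, then $\rho_n-\rho(X_n)\to0$ uniformly.
\item[(ii)] For $\phi\in L^2_0$, we have $\|\xi_N(\phi)\|\le C\|\phi\|$, and the functions $|\xi_N(\phi)|^2$ are uniformly integrable. For real $\phi\in\fh$, we have $\E e^{i\xi_N(\phi)}\to e^{-\|\phi\|^2/2}$.
\item[(iii)] If $q\in L^1(\mu\otimes\mu)$, then $N^{-2}\sum_{i\ne j}q(v_i,v_j)\to\iint q\,d\mu d\mu_*$ in $L^1(\PP_N)$.
\item[(iv)] Let $\psi:\R^3\to\R^p$ have components in $L^2_0$, and let $\Gamma_\psi$ be the centered Gaussian law with the covariance of $\psi$. If $\Theta$ is bounded and uniformly continuous, and $n/N\to t\in(0,1)$, then
$$\operatorname{Sym}\Theta(\xi_n(\psi))-\int\Theta\big(\sqrt t\,\xi_N(\psi)+\sqrt{1-t}\,y\big)\,d\Gamma_\psi(y)\longrightarrow0\quad\text{in probability.}$$
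\end{itemize}
\end{lemma}

\begin{proof}
Statement (i) follows from \eqref{rhon} and the local limit theorem.

For (ii), we split $\xi_N(\phi)$ into two sums of at most $2N/3$ terms. By (i), the law of each sum is dominated by a constant times its law for independent variables. This gives the bound and the uniform integrability. Next, let $\phi\in\fh$ be real and $n/N\to t\in(1/2,1)$. Since $\phi$ is orthogonal to $\iota$, the usual central limit theorem and (i) give
$$\E e^{i\xi_n(\phi)}=\int\rho_n\,e^{i\xi_n(\phi)}d\mu^{\otimes n}\to e^{-\|\phi\|^2/2}.$$
By (i) again, $\limsup\|\xi_N(\phi)-\xi_n(\phi)\|\le C\sqrt{1-t}\,\|\phi\|$. We then let $t\to1$.

For bounded $q$, (iii) follows by computing the second moment with (i) for $n\le4$. The general case follows by density, since $\rho_2$ is bounded.

For (iv), we use the central limit theorem for sampling without replacement \cite{Haj}, in the following form. Let $a_1,\dots,a_N\in\R^p$ have mean $\bar a$, an empirical covariance converging to a matrix $M$, and $\max_i|a_i-\bar a|=o(\sqrt N)$. If $A$ is a uniformly chosen subset of $n$ indices, then $n^{-1/2}\sum_{i\in A}(a_i-\bar a)$ converges in law to the centered Gaussian law with covariance $(1-t)M$. By (i) and (iii), these hypotheses hold in probability for $a_i=\psi(v_i)$. Moreover $\sqrt n\,\bar a=\sqrt{n/N}\,\xi_N(\psi)$. The convergence is uniform over the translates of $\Theta$, which are equicontinuous, and (iv) follows.
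\end{proof}

\subsection{Miscellanea on the Fock space}\label{sec:fock}

\subsubsection{Coherent states}
Let $\mathfrak k$ be $\fh$ or $L^2_0$, and $\cF(\mathfrak k)=\bigoplus_{k\ge0}\mathfrak k^{\otimes_sk}$. The number operator $\fn$ equals $k$ on the $k$-th summand. For a nonnegative real operator $S$ on $\mathfrak k$, the operator $d\Gamma(S)$ has the form $\sum_kk\langle S^{(1)}\psi_k,\psi_k\rangle$, where $S^{(1)}$ acts on the first variable. For real $\phi\in\mathfrak k$, the coherent state is
\begin{equation}\label{coh}
e_\phi=e^{-\|\phi\|^2/2}\bigoplus_{k\ge0}\frac{(i\phi)^{\otimes k}}{\sqrt{k!}} .
\end{equation}
These vectors are total, and a direct computation gives
\begin{gather}
\langle e_\phi,e_\psi\rangle=e^{-\|\phi-\psi\|^2/2},\qquad\langle d\Gamma(S)e_\phi,e_\psi\rangle=\langle S\phi,\psi\rangle\,e^{-\|\phi-\psi\|^2/2},\label{cohform}\\
t^{\fn/2}e_\phi=e^{-(1-t)\|\phi\|^2/2}\,e_{\sqrt t\,\phi}.\label{mehler}
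\end{gather}
The span of the $e_\phi$, with $\phi$ in the form domain of $S$, is dense and invariant under the semigroup generated by $d\Gamma(S)$. It is therefore a form core. The identification $\cF(L^2_0)=L^2(\R^4,\mathfrak g)\otimes\cF$ sends $e_{a\cdot\iota+\phi_\perp}$ to $e^{ia\cdot X}\otimes e_{\phi_\perp}$.

\subsubsection{The Hoeffding decomposition}
On $L^2(\mu^{\otimes n})$, let $P_i$ be the integration in $v_i$, and $Q_i=1-P_i$. A symmetric function has a unique orthogonal decomposition
\begin{equation}\label{hoeff}
\Psi=\sum_{k=0}^n\Psi^{(k)},\qquad\Psi^{(k)}=\binom nk^{-1/2}\sum_{|I|=k}\psi_k(v_I),\qquad\psi_k\in(L^2_0)^{\otimes_sk}.
\end{equation}
The map $U_n\Psi=(\psi_k)_{k\le n}$ is an isometry into $\cF(L^2_0)$; it is the map used in \cite{LNSS}. It transforms $\sum_iQ_i$ into $\fn$. Hence, for every function $Z$ that does not depend on $v_n$,
\begin{equation}\label{number}
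\langle\fn\,U_n\Psi,U_n\Psi\rangle=n\|Q_n\Psi\|^2\le n\|\Psi-Z\|^2 .
\end{equation}
Given a truncation $\wt B$, we set
$$\wt K_n=\frac1n\sum_{i<j}W_{ij},\qquad W_{ij}\Psi=\int\wt B(v_i-v_j,\sigma)\big(\Psi-\Psi^{ij}_\sigma\big)d\sigma .$$

\begin{lemma}\label{lem:fock}
The following statements hold, with constants independent of $n$.
\begin{itemize}
\item[(i)] We have $0\le\wt K_n\le C\sum_iQ_i$, and $\langle\wt K_n\Psi^{(k)},\Psi^{(l)}\rangle=0$ when $|k-l|\ge2$.
\item[(ii)] If $\Psi^{(k)}=0$ for $k>k_0$, then
$$\big|\langle\wt K_n\Psi,\Psi\rangle-\langle d\Gamma(\wt\cL)U_n\Psi,U_n\Psi\rangle\big|\le C_{k_0}n^{-1/2}\|\Psi\|^2 .$$
\item[(iii)] For real $\phi\in L^2_0$, we have $U_ne^{i\xi_n(\phi)}\to e_\phi$ in norm as $n\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
The operator $W_{12}$ is bounded and nonnegative, acts only on $(v_1,v_2)$, and annihilates the range of $P_1P_2$. Thus $W_{12}\le C(Q_1+Q_2)$. Moreover $W_{12}$ only connects components on which $Q_1+Q_2$ equals $1$ or $2$. This proves (i).

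For (ii), we write $\Psi=P_1P_2\Psi+u+z$, with $u=(Q_1P_2+P_1Q_2)\Psi$ and $z=Q_1Q_2\Psi$. Then
$$\|u\|\le C_{k_0}n^{-1/2}\|\Psi\|,\qquad\|z\|\le C_{k_0}n^{-1}\|\Psi\|,$$
so that
$$\langle\wt K_n\Psi,\Psi\rangle=\frac{n-1}2\langle W_{12}(u+z),u+z\rangle=\frac{n-1}2\langle W_{12}u,u\rangle+O(n^{-1/2})\|\Psi\|^2 .$$
We have $u=h(v_1)+h(v_2)$, where the function
$$h(v)=\sum_k\binom nk^{-1/2}\sum_{J\subset\{3,\dots,n\},\,|J|=k-1}\psi_k(v,v_J)$$
depends on $v_3,\dots,v_n$ as parameters. The definition of $\wt\cD$ gives $\langle W_{12}u,u\rangle=2\int\wt\cD(h)\,d\mu^{\otimes(n-2)}$. By orthogonality in the parameters,
$$\frac{n-1}2\langle W_{12}u,u\rangle=(n-1)\sum_k\frac{\binom{n-2}{k-1}}{\binom nk}\langle\wt\cL^{(1)}\psi_k,\psi_k\rangle=\sum_k\Big(1-\frac kn\Big)k\,\langle\wt\cL^{(1)}\psi_k,\psi_k\rangle .$$
This proves (ii).

For (iii), we write $e^{i\phi/\sqrt n}=c_n(1+h_n/\sqrt n)$ with $h_n\in L^2_0$. Then $c_n^n\to e^{-\|\phi\|^2/2}$ and $h_n\to i\phi$ in $L^2(\mu)$. The $k$-th component of $U_ne^{i\xi_n(\phi)}$ is $c_n^n\binom nk^{1/2}n^{-k/2}h_n^{\otimes k}$, which converges to the $k$-th component of $e_\phi$. Both vectors have norm one, so the convergence holds in norm.
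\end{proof}

\end{document}
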